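# Convergence of perturbation theory in topologically ordered lattice models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider frustration-free quantum spin systems on $\mathbb Z^d$ with a local gap and local topological order. We prove that ground state perturbation theory converges in a disc whose radius does not depend on the volume. This covers models with non-abelian anyons. We also construct a convergent weak coupling expansion for lattice gauge theory with an arbitrary finite gauge group. Both results come from one polymer expansion, which also shows that weak mixing implies analyticity of the pressure.

## 1. Introduction

### 1.1. Background

Topologically ordered phases are usually studied by perturbing a solvable Hamiltonian. Bravyi, Hastings and Michalakis [7], and Michalakis and Zwolak [21], proved that a small perturbation does not close the spectral gap. Their theorems concern self-adjoint perturbations. They leave open whether the perturbation series converges in a large system, and whether the ground state is analytic in the coupling.

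The standard tool for such questions is a cluster expansion. It requires the weight of a set of defects to factorize over its connected components. This fails in a non-abelian model, because two distant defect lines interact when they are linked.

The same obstacle appears in lattice gauge theory with a finite non-abelian group. Borgs [4] pointed out that the weak coupling expansion in [26] does not extend to such groups. Adhikari and Cao [1, Section 1.2] record that no cluster expansion is available for them.

What remains true is that a set of defects factors out when a whole cube around it contains no other defect. It is not enough to use these cubes as polymers. A loop of length $n$ in dimension $D$ has weight $e^{-cn}$, while its cube excludes a volume of order $n^D$.

Our expansion has features in common with the scheme that Forsström, Lenells and Viklund [14] used for the abelian lattice Higgs model. They split a configuration into irreducible pieces over which the activity factorizes, they compare with an interacting reference model, and they integrate out separated variables independently by resampling. Here the separation required of two pieces depends on the size of the *smaller* one. A small piece may then lie inside a large one, and this makes the expansion converge.

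### 1.2. Preliminary notation

Distances and diameters refer to the $\ell^\infty$ norm. A *cube* is a set $B_\ell(x)=\{y:|y-x|\le\ell\}$ of lattice points, and $B_\ell=B_\ell(0)$. We write $\|\mu\|$ for the total variation of a complex measure $\mu$.

### 1.3. The models

**Quantum spin systems.** Each site of $\mathbb Z^d$, $d\ge1$, carries a copy of $\mathbb C^q$. Fix an integer $r\ge1$ and operators $0\le h_x\le1$ supported in $B_r(x)$. They need not commute. For a cube $B$, let $H_B=\sum_{x\in B}h_x$, and let $P_B$ be the projection onto its kernel. We assume the following for all $x$ and $\ell$.

**[Q1]** (No frustration.) There is a state $\omega$ with $\omega(h_x)=0$ for all $x$.

**[Q2]** (Local gap.) $H_{B_\ell(x)}\ge\gamma_\ell(1-P_{B_\ell(x)})$, where $\ell\gamma_\ell\to\infty$.

**[Q3]** (Local topological order.) If $A$ is supported in $B_\ell(x)$ and $P=P_{B_{2\ell}(x)}$, then $\|PAP-\omega(A)P\|\le\Delta_\ell\|A\|$, where $\Delta_\ell\to0$.

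We work in the GNS representation of $\omega$, with cyclic vector $\Omega$. The Hamiltonian $H\ge0$ is the closure of $A\Omega\mapsto\lim_{B}H_BA\Omega$, defined for local $A$. It is self-adjoint (see [5, Section 6.2]), and hence $e^{-tH_B}\to e^{-tH}$ strongly as $B\uparrow\mathbb Z^d$.

A *perturbation* is a family of self-adjoint operators $V_x$ supported in $B_r(x)$, with $\|V_x\|\le1$. For finite $\Lambda$, put $V_\Lambda=\sum_{x\in\Lambda}V_x$.

**Lattice gauge theory.** Let $G$ be a finite group. A configuration $\sigma$ assigns an element $\sigma_e\in G$ to each positively oriented edge of $B_N\subset\mathbb Z^d$. Let $\sigma_p$ be its holonomy around a positively oriented plaquette $p$. For a class function $\varphi:G\to\mathbb C$ with $\varphi(1)=1$, and any $\psi:G\to\mathbb C$, define
$$Z_N(\varphi,\psi)=|G|^{1-|B_N|}\sum_\sigma\prod_p\varphi(\sigma_p)\prod_e\bigl(1+\psi(\sigma_e)\bigr).\tag{1.1}$$
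The Wilson action in a faithful unitary representation $\rho$ corresponds to $\varphi(g)=e^{\beta(\operatorname{Re}\operatorname{tr}\rho(g)-\dim\rho)}$. Pure gauge theory has $\psi=0$. The choice $1+\psi=e^{\kappa\operatorname{Re}\operatorname{tr}\rho}$ gives the model with a $G$-valued Higgs field in unitary gauge.

### 1.4. Main results

**Theorem 1.1.** *Assume [Q1]–[Q3]. There are $z_0>0$ and $C<\infty$ such that the following hold for every perturbation and every finite $\Lambda$.*

*(i) For real $z$ with $|z|<z_0$, the bottom of the spectrum of $H+zV_\Lambda$ is a simple eigenvalue $E_\Lambda(z)$. Let $\omega_{\Lambda,z}$ be the corresponding state.*

*(ii) If $A$ is supported in a finite set $F$, then $E_\Lambda(z)$ and $\omega_{\Lambda,z}(A)$ extend holomorphically to the disc $|z|<z_0$, where*
$$|E_\Lambda(z)|\le|\Lambda|,\qquad|\omega_{\Lambda,z}(A)|\le C^{|F|}\|A\|.$$

*(iii) As $\Lambda\uparrow\mathbb Z^d$, the function $\omega_{\Lambda,z}(A)$ converges uniformly on this disc. If $h$ and $V$ are translation invariant, then the ground state energy density*
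$$e(z)=\lim_{N\to\infty}|B_N|^{-1}\min\operatorname{spec}(H_{B_N}+zV_{B_N})$$
*also extends holomorphically to the disc.*

In particular, the Rayleigh–Schrödinger coefficient of order $n$ for the energy is at most $|\Lambda|z_0^{-n}$ in absolute value.

*Remark 1.2.* For commuting projections, [Q2] holds with $\gamma_\ell=1$. Kitaev's quantum double models and the Levin–Wen models satisfy [Q3] with $\Delta_\ell=0$ for large $\ell$ [10, 25]. Theorem 1.1 therefore applies to them, whether or not their anyons are abelian.

*Remark 1.3.* Assumption [Q3] requires no rate of decay, in contrast with [21, 22]. On the other hand, those papers allow a faster decay of the local gap and perturbations of infinite range. We do not prove a gap for the perturbed system, and we do not use one.

Our second theorem answers the question for gauge theories.

**Theorem 1.4.** *For $d\ge3$ there is $\eta_d>0$ with the following property. For every finite group $G$ and every $N$, the function $Z_N$ has no zeros in the domain*
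$$\sum_{g\ne1}|\varphi(g)|<\eta_d,\qquad\max_g|\psi(g)|<\eta_d,$$
*and $\log Z_N$ has an expansion of the form (1.2) below. As $N\to\infty$, the free energy $|B_N|^{-1}\log Z_N$ and the expectation of every local function converge uniformly on this domain to holomorphic functions.*

Thus the low temperature series for the Wilson action converges, and the model is analytic in $(\beta,\kappa)$ for large $\beta$ and small $|\kappa|$.

The method also applies to classical spin systems. Consider a translation invariant interaction of finite range on $\mathbb Z^d$, with finitely many spin values. Let $\mu_B^\eta$ be its Gibbs measure in $B$ with boundary condition $\eta$. Let $m_\ell$ be the largest total variation distance between the marginals on $B_\ell$ of $\mu^\eta_{B_{2\ell}}$ and $\mu^{\eta'}_{B_{2\ell}}$, over all $\eta,\eta'$.

**Theorem 1.5.** *Suppose that $m_\ell\to0$. Let $g$ be a real local function with translates $g_x$, and let $p(z)$ be the pressure obtained by multiplying the Gibbs weights by $\exp(z\sum_xg_x)$. Then $p$ is analytic at $z=0$.*

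All three theorems follow from a general one. Attach a formal variable $\xi_x$ to each $x\in\mathbb Z^D$, and put $\xi_S=\prod_{x\in S}\xi_x$ for finite $S$. Let $\mathcal A(U)$ be the span of the monomials $\xi_S$ with $S\subset U$. We only multiply polynomials in disjoint sets of variables.

Let $\langle\cdot\rangle$ be a linear functional on $\mathcal A(\mathbb Z^D)$ with $\langle1\rangle=1$. It need not be positive. Set
$$Z_\Lambda=\Bigl\langle\prod_{x\in\Lambda}(1+\xi_x)\Bigr\rangle=\sum_{S\subset\Lambda}\langle\xi_S\rangle.$$
Let $a,\ell_0\ge1$ be integers and let $\varepsilon,\delta\ge0$. We assume that for each cube $B$ there is a seminorm $\|\cdot\|_B$ on $\mathcal A(B)$ such that the following hold.

**[A1]** $|\langle f\rangle|\le\|f\|_B$.

**[A2]** Suppose that cubes $Q_1,\dots,Q_m$, $m\ge0$, and a set $Y$ lie in $B$ at mutual distances greater than $\ell_0$. If $f_i\in\mathcal A(Q_i)$, then
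$$\|\xi_Yf_1\cdots f_m\|_B\le\varepsilon^{|Y|}\prod_i\|f_i\|_{Q_i}.$$

**[A3]** If $\ell\ge\ell_0$ and $f\in\mathcal A(B_\ell(x))$, then $\|f-\langle f\rangle\|_{B_{a\ell}(x)}\le\delta\|f\|_{B_\ell(x)}$.

**Theorem 1.6.** *There are $\delta_0(D,a)>0$ and $\varepsilon_0(D,a,\ell_0)>0$ with the following property. If [A1]–[A3] hold with $\delta\le\delta_0$ and $\varepsilon\le\varepsilon_0$, then there are numbers $\Phi(U)$, indexed by the finite non-empty sets, such that for all finite $\Lambda$ and all $x$,*
$$Z_\Lambda=\exp\sum_{U\subset\Lambda}\Phi(U),\qquad\sum_{U\ni x}(1+\operatorname{diam}U)|\Phi(U)|\le1.\tag{1.2}$$
*The number $\Phi(U)$ is determined by the moments $\langle\xi_S\rangle$, $S\subset U$, by a rule that commutes with translations. If the moments depend holomorphically on a parameter and the assumptions hold throughout, then so does $\Phi(U)$.*

### 1.5. Relation to other work

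Convergent ground state expansions are well known for perturbations of classical and on-site Hamiltonians; see for example [11, 17, 28]. Yarotsky [28] also treated the AKLT chain. Klich [18] used a cluster expansion for a class of commuting models that includes the toric code, and De Roeck and Salmhofer [12] treated gapped free fermions. The stability theorems [7, 21, 22] cover general topological order, but rely on unitary flows and Lieb–Robinson bounds. To our knowledge, a volume independent radius of convergence was not known under [Q1]–[Q3], even for commuting projections.

For finite abelian gauge groups, the weak coupling expansion is in [26]. For non-abelian groups, Cao [8] found the leading order of Wilson loop expectations, and Adhikari and Cao [1] proved exponential decay of correlations. Both works use probabilistic arguments at real coupling. An expansion in knots was claimed in [27]. According to [1], much of its proof is omitted and could not be reconstructed.

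For classical spins, analyticity follows from strong mixing [13, 23], which fails in some systems that satisfy the hypothesis of Theorem 1.5. Ott [24] derived analyticity from weak mixing for the Ising model, using monotonicity.

Several ingredients below have earlier sources. Separation of defects relative to their size, and counting them scale by scale, go back to Fröhlich and Spencer [15]; a pairwise form of the separation appears in [9]. Lemma 3.3 is a version of the sparsity arguments of Gács [16] and of Bravyi and Haah [6]. Poisson representations of quantum spin systems are used in [2], and Lemma 6.2 is an operator analogue of the regeneration construction for Markov chains [3]. What we add is the recursive centring in Section 4, which turns these separation rules into a hard-core gas, and the contraction estimate in Section 6.

### 1.6. Structure of the paper

Section 2 recalls the convergence criterion that we use. In Section 3 we define islands, and in Section 4 we use them to define activities. Section 5 bounds the sum of the activities. Sections 6 and 7 verify [A1]–[A3] for quantum spin systems and for gauge theories. The theorems are proved in Section 8.

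## 2. Preliminaries

Consider a countable set of *polymers* $X$, with complex activities $\zeta(X)$ and a reflexive, symmetric relation $\not\sim$ of *incompatibility*. For a finite family $\mathcal P$ of polymers, let $Z(\mathcal P)$ be the sum of $\prod\zeta(X)$ over its pairwise compatible subfamilies. A *cluster* is a finite family that is connected under $\not\sim$. We write $\mathcal C\not\sim X$ if some member of $\mathcal C$ is incompatible with $X$.

**Theorem 2.1** (Kotecký and Preiss [19]). *Suppose that functions $u,v\ge0$ satisfy*
$$\sum_{X'\not\sim X}|\zeta(X')|e^{u(X')+v(X')}\le u(X)$$
*for every $X$. Then $Z(\mathcal P)\ne0$ for every finite $\mathcal P$. Moreover, there is a unique function $\Phi^T$ on clusters with $\log Z(\mathcal P)=\sum_{\mathcal C\subset\mathcal P}\Phi^T(\mathcal C)$, and*
$$\sum_{\mathcal C\not\sim X}|\Phi^T(\mathcal C)|\exp\Bigl(\sum_{X'\in\mathcal C}v(X')\Bigr)\le u(X).$$

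Here the logarithm is continued along $t\zeta$, $0\le t\le1$, from the value $0$ at $t=0$.

In Sections 3–5 we assume [A1]–[A3] and put
$$\lambda=28a,\qquad L_k=\ell_0\lambda^k\quad(k\ge0).$$
All sets of sites in these sections are finite.

## 3. Islands

This section describes the pieces into which a set of defects will be split.

**Definition 3.1.** The *level* $k(X)$ of a non-empty set $X$ is the least $k\ge0$ with $\operatorname{diam}X\le2L_k$. Two non-empty sets $X,X'$ are *compatible* if
$$\operatorname{dist}(X,X')>\tfrac14L_{\min(k(X),k(X'))+1}.$$
A non-empty subset $X\subset S$ is a *$k$-island* of $S$ if $\operatorname{diam}X\le2L_k$ and $\operatorname{dist}(X,S\setminus X)>L_{k+1}/4$. The distance to the empty set is infinite.

Let $\mathcal I_k(S)$ be the family of $k$-islands of $S$. Put
$$I_k(S)=\sum_{j<k}|\mathcal I_j(S)|,\qquad I(X)=I_{k(X)}(X).$$

**Lemma 3.2.** *(i) Distinct $k$-islands of $S$ are disjoint.*

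*(ii) If $\operatorname{dist}(S,S')>L_{k+1}/4$ and $j\le k$, then $\mathcal I_j(S\cup S')=\mathcal I_j(S)\cup\mathcal I_j(S')$.*

*Proof.* For $j\le k$ we have $2L_j<L_{k+1}/4$. So a set of diameter at most $2L_j$ cannot meet two sets whose distance exceeds $L_{k+1}/4$. This gives (ii). It also shows that a $k$-island which meets another one is contained in it, and (i) follows. ∎

The next lemma says that a set with few islands is concentrated on few scales. Let $M_k(X)$ be the largest size of a subset of $X$ whose points have mutual distances greater than $L_k$, and let
$$n(X)=\sum_{k=0}^{k(X)}M_k(X).$$

**Lemma 3.3.** *For every non-empty $X$, we have $k(X)+1\le n(X)\le2|X|+I(X)$.*

*Proof.* The first inequality holds because $M_k\ge1$. For the second, choose $M_{k+1}$ points of $X$ at mutual distances greater than $L_{k+1}$. For each chosen point $x$, select if possible a partner $y\in X$ with $L_k<|x-y|\le L_{k+1}/3$.

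If $x$ has no partner, then $X\cap B_{L_k}(x)$ is a $k$-island, since $L_{k+1}/3-L_k\ge L_{k+1}/4$. Different points $x$ give different islands. The chosen points and their partners have mutual distances greater than $L_k$. Therefore
$$M_k\ge2M_{k+1}-|\mathcal I_k(X)|.$$
Summing over $k<k(X)$ gives $\sum_{k=1}^{k(X)}M_k\le M_0+I(X)$. Finally, $M_0\le|X|$. ∎

## 4. Activity of a set of defects

We now write $Z_\Lambda$ as the partition function of a hard-core gas. Define polynomials $f_k(S)\in\mathcal A(S)$ by $f_0(S)=\xi_S$ and
$$f_{k+1}(S)=f_k\Bigl(S\setminus\bigcup\mathcal I_k(S)\Bigr)\prod_{X\in\mathcal I_k(S)}\bigl(f_k(X)-\langle f_k(X)\rangle\bigr).\tag{4.1}$$
Thus each island is centred, beginning with the smallest scale. Note that $f_k(\emptyset)=1$. The *activity* of a non-empty set $X$ is
$$\zeta(X)=\langle f_{k(X)}(X)\rangle.$$

**Proposition 4.1.** *(i) For every $S$,*
$$\langle\xi_S\rangle=\sum_{\{X_1,\dots,X_m\}}\zeta(X_1)\cdots\zeta(X_m),$$
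*where the sum is over the partitions of $S$ into pairwise compatible sets.*

*(ii) For every non-empty $X$, we have $|\zeta(X)|\le\varepsilon^{|X|}\delta^{I(X)}$.*

If $\delta=0$, only sets with $I(X)=0$ contribute. They play the role of the irreducible configurations of [14]. The proof of the proposition uses the following factorization.

**Lemma 4.2.** *If $\operatorname{dist}(S,S')>L_k/4$, then $f_k(S\cup S')=f_k(S)f_k(S')$.*

*Proof.* This is clear for $k=0$. Suppose that it holds for $k$, and that $\operatorname{dist}(S,S')>L_{k+1}/4$. By Lemma 3.2(ii), the product over islands in (4.1) splits between $S$ and $S'$. The first factor splits by the induction hypothesis. ∎

*Proof of Proposition 4.1.* (i) Lemma 4.2 gives
$$f_k(S)=f_k\Bigl(S\setminus\bigcup\mathcal I_k(S)\Bigr)\prod_{X\in\mathcal I_k(S)}f_k(X).$$
Write each $f_k(X)$ as its mean plus its centred part, and expand. By Lemma 3.2(ii), removing some $k$-islands leaves exactly the other $k$-islands. Hence
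$$f_k(S)=\sum_{\mathcal J\subset\mathcal I_k(S)}\Bigl(\prod_{X\in\mathcal J}\langle f_k(X)\rangle\Bigr)f_{k+1}\Bigl(S\setminus\bigcup\mathcal J\Bigr).\tag{4.2}$$

If $k(X)<k$, then $X$ is its own only $(k-1)$-island, and so $\langle f_k(X)\rangle=0$. Thus only islands of level exactly $k$ contribute to $\mathcal J$, and each contributes $\zeta(X)$.

We claim that $\langle f_k(S)\rangle$ is the sum of $\prod\zeta(X_i)$ over the compatible partitions of $S$ into sets of level at least $k$. This is trivial for $S=\emptyset$. For $S\neq\emptyset$ and $k>k(S)$, both sides vanish.

We proceed by downward induction on $k$. In such a partition, the members of level $k$ are $k$-islands of $S$. Conversely, $k$-islands of level $k$ are compatible with each other and with every subset of the remainder. The induction step is therefore (4.2). The case $k=0$ is (i).

(ii) We show by induction on $k$ that if $x\in X$ and $\operatorname{diam}X\le2L_k$, then
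$$\|f_k(X)\|_{B_{3L_k}(x)}\le\varepsilon^{|X|}\delta^{I_k(X)}.\tag{4.3}$$
Apply (4.1) repeatedly to its first factor. This gives
$$f_k(X)=\xi_Y\prod_i\bigl(f_{j_i}(X_i)-\langle f_{j_i}(X_i)\rangle\bigr),$$
where $Y$ and the sets $X_i$ partition $X$, and $j_i<k$. By Lemma 3.2(ii), $X_i$ is a $j_i$-island of $X$, and
$$I_k(X)=\sum_i\bigl(1+I_{j_i}(X_i)\bigr).$$

Choose $x_i\in X_i$ and put $Q_i=B_{3aL_{j_i}}(x_i)$. Since $3aL_{k-1}\le L_k$, these cubes lie in $B_{3L_k}(x)$. The distance from $x_i$ to $X\setminus X_i$ exceeds $7aL_{j_i}$. So the cubes $Q_i$ and the set $Y$ have mutual distances greater than $\ell_0$.

By [A3] and the induction hypothesis, the $i$th factor has $Q_i$-seminorm at most $\varepsilon^{|X_i|}\delta^{1+I_{j_i}(X_i)}$. Now [A2] gives (4.3), and [A1] gives (ii). ∎

## 5. Summing the activities

In this section we check the hypothesis of Theorem 2.1. Define
$$\theta=\frac1{4\lambda^D},\qquad\delta_0=\frac{\theta^{3^D}}{\lambda},\qquad\varepsilon_0=\frac{\delta_0^2}{2e\,\ell_0^{D+1}}.$$

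**Proposition 5.1.** *If $\delta\le\delta_0$ and $\varepsilon\le\varepsilon_0$, then for every $x$,*
$$\sum_{X:\ \operatorname{dist}(x,X)\le L_{k(X)+1}/4}|\zeta(X)|\,e^{|X|}L_{k(X)+1}\le1.$$

We first prove a counting lemma. A *$k$-cell* is a set $L_ky+\{0,\dots,L_k-1\}^D$ with $y\in\mathbb Z^D$. Let $N_k(X)$ be the number of $k$-cells that meet $X$, and put
$$w_k(X)=\ell_0^{-D|X|}\theta^{N_0(X)+\dots+N_k(X)}.$$

**Lemma 5.2.** *The sum of $w_k(X)$ over the non-empty subsets of a union of $\lambda^D$ $k$-cells is at most $2^{-k}$.*

*Proof.* Let $t_k$ be the sum over the non-empty subsets of one $k$-cell. The weight $w_k$ is multiplicative over $k$-cells, so the sum in the statement equals $(1+t_k)^{\lambda^D}-1$. For the same reason,
$$t_0=\theta\bigl((1+\ell_0^{-D})^{\ell_0^D}-1\bigr)\le2\theta,\qquad t_{k+1}=\theta\bigl((1+t_k)^{\lambda^D}-1\bigr).$$
We have $(1+t)^m-1\le2mt$ when $0\le mt\le1$. Induction gives $t_k\le2^{-k-1}\lambda^{-D}$, and the lemma follows. ∎

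*Proof of Proposition 5.1.* The set $X$ is covered by $M_j(X)$ cubes of radius $L_j$, so $N_j(X)\le3^DM_j(X)$. Let $k=k(X)$. By Proposition 4.1(ii) and Lemma 3.3,
$$|\zeta(X)|e^{|X|}L_{k+1}\le(2\ell_0^{D+1})^{-|X|}\,\delta_0^{n(X)}\,\ell_0\lambda^{n(X)}\le\tfrac12w_k(X).$$
The sets of level $k$ that appear in the sum lie within distance $L_{k+1}/4+2L_k$ of $x$. This region is covered by $\lambda^D$ $k$-cells. By Lemma 5.2, the sum is at most $\frac12\sum_{k\ge0}2^{-k}=1$. ∎

## 6. Resampling in imaginary time

In this section we assume [Q1]–[Q3] and take $D=d+1$. We identify a site $(x,n)\in\mathbb Z^{d+1}$ with the segment $\{x\}\times[n,n+1)$.

A *gate* is a pair $(t,A)$, where $t\in\mathbb R$ and $A$ is an operator of norm at most one with a specified finite support. A *word* $W$ is a finite family of gates. Let $\Pi(W)$ be the product of its operators, with later times to the left. Ties are broken by a fixed rule and play no role.

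For a bounded set $Q\subset\mathbb Z^d\times\mathbb R$, take a Poisson process of rate one on $Q$. Let $\pi_Q$ be the word with a gate $(t,1-h_x)$, of support $B_r(x)$, for each point $(x,t)$ of the process. Summing over the number of points gives
$$\mathbb E\,\Pi(\pi_{B\times[s,t)})=e^{-(t-s)H_B}.\tag{6.1}$$

Suppose that each site $(x,n)$ carries a complex measure $\nu_{x,n}$, with $\|\nu_{x,n}\|\le\varepsilon$, on words whose gates have times in $[n,n+1)$ and supports in $B_r(x)$. Let $\nu_{\xi_S}$ be the image of the product of these measures over $S$ under taking the union of the words. Extend $f\mapsto\nu_f$ linearly, and define
$$\langle f\rangle=\lim_{Q\uparrow\mathbb Z^{d+1}}\int\mathbb E\,\omega\bigl(\Pi(W\cup\pi_Q)\bigr)\,\nu_f(dW),\tag{6.2}$$
where $Q$ runs through cubes. The limit exists. Indeed, if $W$ has gates $(t_i,A_i)$ with $t_1\le\dots\le t_m$, then by (6.1) the integrand tends to
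$$\bigl(\Omega,A_me^{-(t_m-t_{m-1})H}\cdots e^{-(t_2-t_1)H}A_1\Omega\bigr).$$

**Proposition 6.1.** *There is $a=a(d,r)$ with the following property. For every $\delta>0$ there is $\ell_0$ such that the functional (6.2) satisfies [A1]–[A3], for every $\varepsilon$ and every choice of the measures $\nu_{x,n}$ as above.*

We need two lemmas. The first uses the local gap to insert a ground state projection at a random time.

**Lemma 6.2.** *Suppose that $H_B\ge\gamma(1-P_B)$ with $\gamma>0$. Let $J=[s,t)$, and let $\tau-s$ be exponentially distributed with rate $\gamma$. There is a random word $\pi'$, with times in $J$ and supports within distance $r$ of $B$, such that*

*(i) $\mathbb E\,\Pi(W\cup\pi')=\mathbb E\,\Pi(W\cup\pi_{B\times J})$ for every word $W$;*

*(ii) given $\tau<t$, the word $\pi'$ consists of gates with times before $\tau$, the gate $(\tau,P_B)$, and an independent copy of $\pi_{B\times(\tau,t)}$.*

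*The same holds with the direction of time reversed.*

*Proof.* The operator $K=H_B+\gamma P_B-\gamma$ is non-negative. Fix $c>\|K\|$. Before time $\min(\tau,t)$, let $\pi'$ have gates $1-K/c$ at the times of a Poisson process of rate $c$. Continue as in (ii).

Let $T(u',u)$ be the evolution from time $u$ to time $u'$ generated by $-H_B$ and interrupted by the gates of $W$. Define $T'$ in the same way with $H_B+\gamma P_B$ in place of $H_B$. The function $u\mapsto T(t,u)T'(u,s)$ is continuous and piecewise smooth. Integrating its derivative gives
$$T(t,s)=T'(t,s)+\int_s^tT(t,u)\,\gamma P_B\,T'(u,s)\,du.$$
Now $T'(u,s)$ is $e^{-\gamma(u-s)}$ times the interrupted evolution generated by $-K$. By the computation behind (6.1), the right side is $\mathbb E\,\Pi(W\cup\pi')$. The left side is $\mathbb E\,\Pi(W\cup\pi_{B\times J})$. The reversed statement follows by taking adjoints. ∎

The second lemma bounds the speed of propagation. A *chain* is a sequence of gates with increasing times in which consecutive supports intersect. Put
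$$b=160r(4r+1)^d,\qquad R=b\ell,\qquad p_\ell=|B_{5R}|e^{-\ell}.$$

**Lemma 6.3.** *Let $J$ be an interval of length at most $5\ell$. With probability at least $1-p_\ell$, the word $\pi_{B_{5R}\times J}$ contains no chain whose supports have a union of diameter at least $R/2$.*

*Proof.* Such a chain has at least $n=R/(4r)=40(4r+1)^d\ell$ gates. The expected number of chains with $n$ gates is at most
$$|B_{5R}|\frac{(5\ell(4r+1)^d)^n}{n!}\le|B_{5R}|(e/8)^n\le p_\ell.\qquad∎$$

*Proof of Proposition 6.1.* Write a space-time cube as $Q=B_\ell(x)\times J$, with $J$ an interval of real times. A *$Q$-word* is a word whose gates have times in $J$ and supports in $B_{\ell+r}(x)$. A *$Q$-environment* is a word in which no gate with time in $J$ has support meeting $B_{\ell-r}(x)$.

A complex measure $\mu$ on $Q$-words *represents* $f\in\mathcal A(Q)$ if, for every $Q$-environment $W'$,
$$\int\Pi(W'\cup W)\,\mu(dW)=\int\mathbb E\,\Pi(W'\cup W\cup\pi_Q)\,\nu_f(dW).\tag{6.3}$$
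Such measures exist, since we may add $\pi_Q$ to a word drawn from $\nu_f$. Let $\|f\|_Q$ be the infimum of $\|\mu\|$ over them.

For a cube $Q''\supset Q$, the word $\pi_{Q''\setminus Q}$ is a $Q$-environment. Therefore
$$\langle f\rangle=\lim_{Q''\uparrow\mathbb Z^{d+1}}\int\mathbb E\,\omega\bigl(\Pi(W\cup\pi_{Q''\setminus Q})\bigr)\,\mu(dW),\tag{6.4}$$
which proves [A1].

For [A2], let $Q_i$ and $Y$ lie in $Q$, and let $\mu_i$ represent $f_i$ in $Q_i$. Take the union of words drawn from the $\mu_i$, a word drawn from $\nu_{\xi_Y}$, and $\pi_{Q\setminus\bigcup Q_i}$. For each $i$, all the other gates together with any $Q$-environment form a $Q_i$-environment. Applying (6.3) for one $i$ at a time shows that the resulting measure represents $\xi_Yf_1\cdots f_m$ in $Q$. Its total variation is at most $\varepsilon^{|Y|}\prod\|\mu_i\|$.

It remains to prove [A3], with $a=5b$ and $\ell\ge r$. Centre the cubes at the origin, so that
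$$Q=B_\ell\times[-\ell,\ell+1),\qquad Q'=B_{5R}\times[-5R,5R+1).$$
By [A1] and $\|1\|_Q\le1$, we have $\|f-\langle f\rangle\|_Q\le2\|f\|_Q$. At the cost of this factor, assume that $\langle f\rangle=0$. Let $\mu$ represent $f$ in $Q$. Then $W\cup\pi_{Q'\setminus Q}$, with $W$ drawn from $\mu$, represents $f$ in $Q'$. We modify this representation in three steps.

*Step 1: inserting projections.* Put $P=P_{B_{5R}}$ and $\gamma=\gamma_{5R}$. Apply Lemma 6.2 on $B_{5R}\times[-2\ell,-\ell)$, and its reversed form on $B_{5R}\times[\ell+1,2\ell+1)$.

Except with probability at most $2e^{-\gamma\ell}$, the word now has gates $P$ at times $\tau_-<-\ell$ and $\tau_+>\ell+1$. Condition on these times, and call $(\tau_-,\tau_+)$ the *window*. The gates in the window are those of $W$, those of the $Q'$-environment, and Poisson gates in $Q'\setminus Q$. The last are independent of the gates outside the window.

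*Step 2: deleting gates.* Consider chains of Poisson gates in the window. Call a Poisson gate

- *inner* if it ends a chain whose first support meets $B_{\ell+r}$;
- *outer* if it ends a chain whose first support is not contained in $B_{5R-r}$.

Let $E_{\rm in}$ be the event that all inner gates are supported in $B_R$. Let $E_{\rm out}$ be the event that no outer gate has support meeting $B_{3R}$. By Lemma 6.3, each fails with probability at most $p_\ell$.

By stopping a chain at its first offending gate, we see that $E_{\rm in}$, and the list of inner gates on this event, depend only on the Poisson points over $B_{2R}$. Likewise $E_{\rm out}$, and the list of outer gates on this event, depend only on the points outside $B_{2R}$. These two sets of data are independent.

Take the earliest Poisson gate in the window that is neither inner nor outer. Its support is disjoint from those of all earlier gates in the window. It can therefore be moved back to $\tau_-$, where $(1-h_x)P=P$ absorbs it. Repeating this deletes all such gates without changing the product.

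On $E_{\rm in}\cap E_{\rm out}$, the gates of $W$ and the inner gates commute with all other remaining gates in the window. Their ordered product $O$, which is supported in $B_R$, can be placed immediately after $\tau_-$.

*Step 3: averaging.* By the independence in Step 2, integrating out $W$ and the Poisson points over $B_{2R}$ in the window replaces $O\mathbf 1_{E_{\rm in}}$ by
$$\bar O=\int\mathbb E[O\mathbf 1_{E_{\rm in}}\mid\tau_-,\tau_+]\,\mu(dW),\qquad\|\bar O\|\le\|\mu\|.$$

We next bound $\omega(\bar O)$. Keep the window fixed in (6.4). Since $(1-h_x)\Omega=\Omega$, the gates before and after the window can be deleted there. So can the gates in the window that are not inner, by the argument of Step 2. On $E_{\rm in}$ we are left with $\omega(O)$. Since $\langle f\rangle=0$, it follows that $|\omega(\bar O)|\le p_\ell\|\mu\|$.

The projection $P'=P_{B_{2R}}$ satisfies $P'P=PP'=P$. On $E_{\rm out}$, it commutes with the outer gates and with the environment gates in the window. Using the two gates $P$, we may therefore replace $\bar O$ by $P'\bar OP'$. By [Q3],
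$$\|P'\bar OP'\|\le(\Delta_R+p_\ell)\|\mu\|.$$
Divide this operator by its norm, merge it into the gate at $\tau_-$, and multiply the weight of the word by that norm.

On the exceptional events we keep the words from Step 1. Altogether we have a representation of $f$ in $Q'$ with total variation at most
$$\bigl(2e^{-\ell\gamma_{5b\ell}}+3p_\ell+\Delta_{b\ell}\bigr)\|\mu\|.$$
By [Q2] and [Q3], the factor tends to zero as $\ell\to\infty$. This proves [A3] for large $\ell_0$. ∎

## 7. Factorization for gauge fields

In this section we verify the assumptions for (1.1), with $D=d\ge3$. We allow $\psi=\psi_e$ to depend on the edge. Suppose that $\sum_{g\ne1}|\varphi(g)|\le\eta$ and $|\psi_e|\le\eta$.

Write $\varphi=\mathbf 1_{\{1\}}+\varphi'$ and expand the products in (1.1). Call a plaquette or an edge *selected* in a term if it contributes $\varphi'$ or $\psi_e$. Let $\langle\xi_S\rangle$ be the sum of the terms in which the lowest corners of the selected cells form the set $S$. Then $Z_N=\sum_{S\subset B_N}\langle\xi_S\rangle$. Also $\langle1\rangle=1$, because there are $|G|^{|B_N|-1}$ flat configurations.

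**Proposition 7.1.** *This functional satisfies [A1]–[A3] with $a=\ell_0=4$, $\delta=0$ and $\varepsilon=(1+\eta)^{d^2}-1$.*

The two lemmas that we need are variants of facts used in [1, 8].

**Lemma 7.2.** *For every $S$, we have $|\langle\xi_S\rangle|\le\varepsilon^{|S|}$.*

*Proof.* Bound each $|\psi_e|$ by $\eta$. The remaining summand is gauge invariant. Fix $\sigma_e=1$ on the spanning tree formed by the edges $(x,x+\mathbf e_i)$ with $x_j=-N$ for all $j<i$. This cancels the prefactor in (1.1).

In this gauge, the plaquette holonomies determine $\sigma$. Indeed, let $(x,x+\mathbf e_i)$ be an edge outside the tree, and let $j<i$ be the least index with $x_j>-N$. The plaquette at $x-\mathbf e_j$ in the directions $j,i$ consists of this edge, two tree edges, and its translate by $-\mathbf e_j$. We can thus use induction on the sum of the coordinates.

A term with $m$ selected cells is therefore at most $\eta^m$ in absolute value. Each vertex is the lowest corner of at most $d^2$ edges and plaquettes, and the bound follows. ∎

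**Lemma 7.3.** *Let $X\subset B_\ell(x)$.*

*(i) If $\ell\ge4$ and $Y\cap B_{4\ell}(x)=\emptyset$, then $\langle\xi_X\xi_Y\rangle=\langle\xi_X\rangle\langle\xi_Y\rangle$.*

*(ii) The value $\langle\xi_X\rangle$ is the same for all $N$ with $B_{\ell+2}(x)\subset B_N$.*

*Proof.* For (i), we may assume that $X$ and $Y$ are non-empty subsets of $B_N$. Then $2N>3\ell\ge2\ell+4$. Let $\Sigma$ be the part of the boundary complex of $B_{\ell+2}(x)$ that lies in $B_N$.

The complex $\Sigma$ is a union of faces of the box $B_{\ell+2}(x)\cap B_N$, with at least one face in each coordinate direction. If some direction has exactly one face, then $\Sigma$ deformation retracts onto that face. Otherwise $\Sigma$ is a sphere of dimension $d-1\ge2$. In both cases it is connected and simply connected.

No selected cell touches $\Sigma$. So $\sigma|_\Sigma$ is flat, and all flat configurations on $\Sigma$ are gauge equivalent. Given $\sigma|_\Sigma$, the sum over the remaining edges splits into an inner and an outer sum. Each is invariant under gauge transformations at the vertices of $\Sigma$, and hence does not depend on $\sigma|_\Sigma$. Thus
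$$\langle\xi_X\xi_Y\rangle=F_{\rm in}(X)F_{\rm out}(Y),$$
where constants are absorbed in $F_{\rm out}$. The same formula holds with $X$, $Y$ or both replaced by $\emptyset$. Since $\langle1\rangle=1$, this proves (i).

In (ii), $\Sigma$ is the whole sphere. The same argument gives $\langle\xi_X\rangle=F_{\rm in}(X)/F_{\rm in}(\emptyset)$, which does not involve $N$. ∎

*Proof of Proposition 7.1.* Call $f,f'\in\mathcal A(B)$ equivalent in $B$ if $\langle f\xi_Y\rangle=\langle f'\xi_Y\rangle$ whenever $Y\cap B=\emptyset$. Let $\|f\|_B$ be the infimum of $\sum_S|c_S|\varepsilon^{|S|}$ over the polynomials $\sum_Sc_S\xi_S$ equivalent to $f$ in $B$.

Lemma 7.2 gives [A1]. Replacing the factors by equivalent ones, one at a time, gives [A2]. By Lemma 7.3(i), if $f\in\mathcal A(B_\ell(x))$ and $\ell\ge4$, then $f-\langle f\rangle$ is equivalent to zero in $B_{4\ell}(x)$. This is [A3]. ∎

## 8. Proofs of the main results

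We begin with the general theorem and then specialize it.

### 8.1. Proof of Theorem 1.6

Take the finite non-empty subsets of $\mathbb Z^D$ as polymers, with the compatibility of Definition 3.1. By Proposition 4.1(i), $Z_\Lambda$ is the partition function of the polymers contained in $\Lambda$.

If $X'\not\sim X$, then $\operatorname{dist}(x,X')\le L_{k(X')+1}/4$ for some $x\in X$. By Proposition 5.1, Theorem 2.1 applies with $u(X)=|X|$ and $v(X)=\log L_{k(X)+1}$.

Let $\Phi(U)$ be the sum of $\Phi^T(\mathcal C)$ over the clusters with union $U$. For such a cluster,
$$1+\operatorname{diam}U\le\sum_{X\in\mathcal C}L_{k(X)+1}\le\prod_{X\in\mathcal C}L_{k(X)+1}.$$
If $x\in U$, then $\mathcal C\not\sim\{x\}$. This proves (1.2).

Finally, $\Phi(U)=\sum_{U'\subset U}(-1)^{|U\setminus U'|}\log Z_{U'}$. Each $\zeta(X)$ is a polynomial in the moments of subsets of $X$, and its definition commutes with translations. The remaining assertions follow. ∎

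### 8.2. Proof of Theorem 1.1

Take $a$ from Proposition 6.1, then $\ell_0$ corresponding to $\delta_0(d+1,a)$, and then $\varepsilon_0$ from Theorem 1.6. Choose $z_0>0$ with $(1+z_0)e^{z_0}-1\le\varepsilon_0$. Let $|z|<z_0$ and write $H_z=H+zV_\Lambda$.

*The energy.* Let $\nu_{x,n}$ give the weight $(-z)^m\,dt_1\cdots dt_m$ to the word with gates $(t_i,V_x)$, for $m\ge1$ and $n\le t_1<\dots<t_m<n+1$. Its total variation is at most $e^{|z|}-1$. The Dyson series and Theorem 1.6 give, for integers $M\ge1$,
$$\mathcal Z_M:=(\Omega,e^{-MH_z}\Omega)=\exp\sum_{U\subset\Lambda\times[0,M)}\Phi(U).$$

Let $\mathcal U$ be the family of sets $U\subset\Lambda\times\mathbb Z$ with earliest time $0$, and let $t(U)$ be the latest time of $U$. Define
$$E_\Lambda(z)=-\sum_{U\in\mathcal U}\Phi(U).$$
By (1.2), this function is holomorphic and bounded by $|\Lambda|$. By invariance under time translations,
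$$e^{ME_\Lambda}\mathcal Z_M=\exp\Bigl(-\sum_{U\in\mathcal U}\min(M,t(U))\,\Phi(U)\Bigr).\tag{8.1}$$
By (1.2) again, the right side has a finite non-zero limit as $M\to\infty$. For real $z$ we have $\mathcal Z_M>0$. By continuity from $z=0$, its logarithm above is real, and so $E_\Lambda(z)$ is real.

*The ground state.* Consider operators
$$A(s)=\prod_{x\in F}(1+s_xA_x),$$
where $A_x$ acts on the site $x$, $\|A_x\|\le1$ and $|s_x|\le z_0$. They span the local operators. We may assume that $F\subset\Lambda$, by enlarging $\Lambda$ and setting $V_x=0$ on the new sites.

To insert $A(s)$ at time $0$, change $\nu_{x,0}$ for $x\in F$ so that the gate $(0,A_x)$ may be added with weight $s_x$, alone or before the gates $V_x$. The new measure has total variation at most $(1+z_0)e^{z_0}-1\le\varepsilon_0$. To insert a second such operator $A'(s')$ at time $M$, add the sites of $F'\times\{M\}$, each carrying only the gate $(M,A_x')$ with weight $s_x'$.

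By Theorem 1.6, the ratio
$$(\Omega,A'(s')e^{-MH_z}A(s)\Omega)/\mathcal Z_M$$
is the exponential of a sum over the sets $U$ that meet $F\times\{0\}$ or $F'\times\{M\}$. The sets that meet both contribute $O(1/M)$. As $M\to\infty$, the other two contributions converge, one to a limit depending only on $A(s)$ and the other to a limit depending only on $A'(s')$. Together with (8.1), this gives
$$\bigl(\Omega,A'(s')e^{-M(H_z-E_\Lambda)}A(s)\Omega\bigr)\longrightarrow\alpha'(A'(s'))\,\alpha(A(s)),\tag{8.2}$$
with finite non-zero factors.

Let $z$ be real. Taking $A'(s')=A(s)^*$ shows that the spectral measure of $H_z$ in the vector $A(s)\Omega$ is supported in $[E_\Lambda,\infty)$. These vectors span a dense subspace, so $H_z\ge E_\Lambda$. Hence $e^{-M(H_z-E_\Lambda)}$ converges strongly to the spectral projection at $E_\Lambda$. By (8.2), this projection has rank one and does not annihilate $\Omega$. This proves (i).

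*Local expectations.* It follows that, for real $z$,
$$\omega_{\Lambda,z}(A(s))=\lim_{M\to\infty}\frac{(\Omega,e^{-MH_z}A(s)e^{-MH_z}\Omega)}{\mathcal Z_{2M}}=\exp\sum_{\substack{U\subset\Lambda\times\mathbb Z\\U\cap(F\times\{0\})\ne\emptyset}}\bigl(\Phi^s(U)-\Phi(U)\bigr),$$
where $\Phi^s$ belongs to the measures changed at time $0$. The right side is holomorphic in $(z,s)$ and bounded by $e^{2|F|}$. By (1.2), it converges uniformly as $\Lambda\uparrow\mathbb Z^d$.

Cauchy's formula extracts the coefficient of $\prod s_x$, which is the expectation of $\prod A_x$. A general operator $A$ on $F$ is a combination of $q^{2|F|}$ products of matrix units, with coefficients bounded by $\|A\|$. This proves (ii) with $C=q^2e^2/z_0$, and the first part of (iii).

*The energy density.* Let $h$ and $V$ be translation invariant. Then so is $\omega$, since [Q3] determines it. By (1.2),
$$\frac{E_{B_N}(z)}{|B_N|}\longrightarrow-\sum_{U\ni0}\frac{\Phi(U)}{|U|}$$
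uniformly on the disc.

It remains to identify this limit with $e(z)$ for real $z$. Let $E'_N$ be the lowest eigenvalue of $H_{B_N}+zV_{B_N}$. Since $H\ge H_{B_N}$, we have $E_{B_N}\ge E_N'$. For the converse, take the product of a corresponding eigenstate on $B_{N+r}$ with the restriction of $\omega$ to the complement. This state is a finite mixture of vector states $A\Omega$ with $A$ local. Its energy is at most $E'_N+|B_{N+2r}\setminus B_N|$. Hence $E_{B_N}-E_N'=O(N^{d-1})$. ∎

### 8.3. Proof of Theorem 1.4

Choose $\eta_d\le1$ with $(1+3\eta_d)^{d^2}-1\le\varepsilon_0(d,4,4)$. By Proposition 7.1 and Theorem 1.6, we have $Z_N\ne0$ and
$$\log Z_N=\sum_{x\in B_N}\ \sum_{x\in U\subset B_N}\frac{\Phi_N(U)}{|U|}.$$

By Lemma 7.3(ii) and its proof, $\Phi_N(U)$ equals a translation invariant function $\Phi(U)$, independent of $N$, whenever $\operatorname{dist}(U,B_N^c)>\operatorname{diam}U+2$. The bound in (1.2) now shows that $|B_N|^{-1}\log Z_N$ converges uniformly to $\sum_{U\ni0}\Phi(U)/|U|$.

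Every local function is a linear combination of products $\prod_{e\in F}(1+A_e(\sigma_e))$ with $|A_e|\le\eta_d$. Inserting such a product replaces $\psi$ on the edges of $F$ by $(1+\psi)(1+A_e)-1$, which is bounded by $3\eta_d$. Its expectation is therefore
$$\exp\sum_U\bigl(\Phi_N'(U)-\Phi_N(U)\bigr),$$
where $\Phi'_N$ belongs to the modified model. Only sets containing the lowest corner of an edge of $F$ contribute. The same argument gives uniform convergence as $N\to\infty$. All the limits are holomorphic, being uniform limits of holomorphic functions. ∎

### 8.4. Proof of Theorem 1.5

Since $m_\ell\to0$, there is a unique Gibbs measure $\mu$, and it is translation invariant. Choose $r$ at least the range of the interaction, and such that $g$ depends only on $B_r$. Substitute $\xi_x=e^{zg_x}-1$, and define
$$\langle f\rangle=\mu(f),\qquad\|f\|_B=\sup_\eta|\mu_B^\eta(f)|.$$

The DLR equations give [A1]. For [A2], take $\ell_0\ge r$ and condition on all spins outside the cubes $Q_i$. The factor $\xi_Y$ is then fixed, and the factors $f_i$ are independent. So [A2] holds with $\varepsilon=e^{|z|\|g\|_\infty}-1$.

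If $f\in\mathcal A(B_\ell)$ and $\ell\ge r$, then $\eta\mapsto\mu^\eta_{B_\ell}(f)$ depends only on the spins in $B_{2\ell}$. Consequently,
$$\|f-\langle f\rangle\|_{B_{4\ell}}\le2m_{2\ell}\|f\|_{B_\ell}.$$
This is [A3] with $a=4$ and $\delta\le\delta_0$, once $\ell_0$ is large.

For small $|z|$, Theorem 1.6 shows that
$$|B_N|^{-1}\log\mu\Bigl(\exp\Bigl(z\sum_{x\in B_N}g_x\Bigr)\Bigr)$$
converges uniformly to a holomorphic function. For real $z$ the limit is $p(z)-p(0)$, because boundary conditions change the logarithm of a partition function by $O(N^{d-1})$; see [20, Chapter 6]. ∎
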